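\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{LeABC}{Lemma}
\renewcommand{\theLeABC}{\Alph{LeABC}}
\newtheorem{ThmABC}[LeABC]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathcal A}
\newcommand{\CCC}{\mathcal C}
\newcommand{\HHH}{\mathcal H}
\newcommand{\NNN}{\mathcal N}
\newcommand{\TTT}{\mathcal T}
\newcommand{\VVV}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\Fq}{\mathfrak q}
\newcommand{\Fu}{\mathfrak u}
\newcommand{\One}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
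\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Perfect complexes on quantum general linear groups]{Perfect complexes on quantum general linear groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider quantum $\GL_n$ at a root of unity of odd order $\ell\ge n$ over a field of odd characteristic. We show that the Balmer spectrum of its derived category of finite dimensional representations is the space of invariant homogeneous primes of a scheme of infinite sequences of commuting nilpotent matrices. For smaller odd $\ell$ it is a closed subspace.
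\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>2$ and an element $q\in k^\times$ of odd order $\ell>1$. Let $G=\GL_n$, with Lie algebra $\Fg$, and let $G_q$ be the corresponding quantum group. The category $\Perf(BG_q)=D^b(\rep G_q)$ is a rigid braided tensor triangulated category. Its cohomology ring is just $k$, so cohomology gives no information on its Balmer spectrum. The spectrum is governed instead by the following varieties.

Let $\VVV_r$ be the variety of tuples $(X,B_0,\dots,B_{r-1})$ of pairwise commuting $n\times n$ matrices with $B_s^p=0$ for all $s$, and let $\NNN_r\subseteq\VVV_r$ be the locus where $X$ is nilpotent. Let $k[\VVV]$ and $k[\NNN]$ be the unions of their coordinate rings along the forgetful maps. We grade these rings by $\ZZ[1/p]$, giving degree $p$ to the entries of $X$ and degree $p^{-s}$ to those of $B_s$. The group $G$ acts by conjugation, and $\Spec^h_G$ will denote the space of $G$-stable homogeneous prime ideals.

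\begin{ThmABC}\label{Th:A}
There is a closed embedding
\[
\Spc(\Perf(BG_q))\longrightarrow\Spec^h_G k[\NNN].
\]
For $\ell\ge n$ it is a homeomorphism.
\end{ThmABC}

\subsubsection*{Translation into ideals}

For $\ell\ge n$ the theorem attaches to every complex $M$ a closed $G$-stable cone $\sigma(M)$ of commuting nilpotent sequences, defined by finitely many equations. Every such cone occurs, and $L$ belongs to the thick tensor ideal $\gen M$ generated by $M$ iff $\sigma(L)\subseteq\sigma(M)$. Thick tensor ideals thus correspond to Thomason subsets of $\Spec^h_Gk[\NNN]$. Already for $n=2$ the spectrum has infinite dimension: it consists of the bihomogeneous primes of $k[a,b_0,b_1,\dots]$, where $\deg a=(1,p)$ and $\deg b_s=(1,p^{-s})$.

\subsubsection*{Related results}

Lau \cite{Lau} proves that the Balmer spectrum of a commutative finite locally free Hopf algebroid is the homogeneous spectrum of its cohomology, which extends the case of finite group schemes \cite{FP1,BIKP}. The Hopf algebra $k[G_q]$ is neither commutative nor finite. Over the complex numbers, tensor ideals for quantum groups at roots of unity are treated in \cite{Os,BKN}, and they are described by a single nilpotent element. In characteristic $p$ there is an infinite tower of Frobenius--Lusztig kernels, whose cohomology is studied in \cite{Dr}. For ordinary algebraic groups of exponential type, Friedlander \cite{Fr1} defined supports in the set of sequences $(B_s)$, and in \cite{Fr2} he classified the ideals that are complete with respect to a Frobenius kernel. Our support in \S\ref{Se:Support} is his with one further coordinate.

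\subsubsection*{What remains open}

For $\ell<n$ we identify the image in Theorem \ref{Th:A} with the support of one specific complex, but we do not find its equations. We expect the equation $X^\ell=0$. Other root systems, even $\ell$, and $p=2$ are not treated.

\subsubsection*{A commutative model}

Let $\Lambda$ be the exterior algebra on $\Fg$, with generators in degree $-1$, and let $\AAA$ be the derived category of finite dimensional $G$-equivariant dg $\Lambda$-modules. These are the coherent complexes on the derived stack $[(0\times_{\Fg}0)/G]$, with convolution as tensor product.

\begin{ThmABC}\label{Th:B}
The space $\Spc(\AAA)$ is homeomorphic to $\Spec^h_Gk[\VVV]$.
\end{ThmABC}

In \S\ref{Se:Support} a rank condition assigns to $M\in\AAA$ a set of sequences $\supp M$. This set is \emph{admissible}, that is, it is the inverse image of a closed $G$-stable cone in some $\VVV_r$. Theorem \ref{Th:B} amounts to two statements.

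\begin{LeABC}\label{Le:C}
If $\supp M\subseteq\supp N$, then $M\in\gen N$.
\end{LeABC}

This is shown in \S\ref{Se:Detection} by an induction on unipotent subgroups, modelled on Serre's argument with Steenrod operations \cite{Se} and its infinitesimal version \cite{SFB2}. We work with ring objects, since the cohomology rings that occur are not noetherian.

\begin{LeABC}\label{Le:D}
Every admissible set is the support of an object of $\AAA$.
\end{LeABC}

There are too few cohomology classes for the usual Koszul construction. In \S\S\ref{Se:Steinberg}--\ref{Se:Realisation} we compute the supports of the Steinberg modules and then translate these supports by means of the universal $p$-nilpotent operator of \cite{FP2}.

\subsubsection*{Passage to the quantum group}

The two categories are linked as follows.

\begin{LeABC}\label{Le:E}
There is an exact functor $\Psi\colon\AAA\to\Perf(BG_q)$ which preserves the unit and commutes with tensoring by representations of $G$. It has a left adjoint $\Phi$, and for $M\in\Perf(BG_q)$ and $F\in\AAA$ we have
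\[
\Psi\Phi M\in\gen M,\qquad \Phi(M\otimes\Psi F)\cong\Phi M\otimes F.
\]
\end{LeABC}

The functors are built in \S\S\ref{Se:REA}--\ref{Se:Descent}. The small quantum group is a complete intersection quotient of the reflection equation algebra, and we pass from it to an exterior algebra, as is done for commutative rings in \cite{CI}; see \cite{NP} for related uses of such presentations. The quantum Steinberg module then converts $G_q$-equivariance into $G$-equivariance.

\section{Preliminaries}

Throughout, $K$ denotes an algebraically closed extension of $k$.

\subsection{Admissible sets}

Let $\VVV_\fin(K)$ be the set of sequences $(X,B_0,B_1,\dots)$ of commuting matrices over $K$ with $B_s^p=0$ for all $s$ and $B_s=0$ for almost all $s$. A subset of $\VVV_\fin(k)$ is admissible if it is the inverse image of a closed subset of some $\VVV_r$ which is stable under $G$ and under the scalings
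\begin{equation}\label{Eq:scale}
(X,(B_s))\mapsto(c^pX,(c^{1/p^s}B_s)),\qquad c\in k^\times.
\end{equation}
As $G\times\GG_m$ is connected, these subsets of $\VVV_r$ correspond to the closed subsets of the noetherian spectral space $\Spec^h_Gk[\VVV_r]$. In the limit, admissible sets $\Sigma$ correspond to the closed subsets $|\Sigma|$ of the spectral space $\Spec^h_Gk[\VVV]$ with quasi-compact complement.

\begin{Lemma}\label{Le:Stone}
Let $\TTT$ be a rigid braided tensor triangulated category and $\Sigma$ an admissible set. Let $\sigma$ be a surjection from the objects of $\TTT$ to the admissible subsets of $\Sigma$ such that $L\in\gen M$ iff $\sigma(L)\subseteq\sigma(M)$. Then $\Spc(\TTT)\cong|\Sigma|$.
\end{Lemma}

\begin{proof}
The theory of \cite{Ba} applies unchanged to braided categories. By rigidity all thick tensor ideals are radical, so the ideals $\gen M$ form the lattice of closed subsets of $\Spc(\TTT)$ with quasi-compact complement. A spectral space is determined by this lattice.
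\end{proof}

\subsection{One-parameter subgroups}

We have $\Dist(\GG_a)=K[u_0,u_1,\dots]/(u_i^p)$, where $u_i$ extracts the coefficient of $t^{p^i}$. The elements $u_0,\dots,u_{R-1}$ generate the distribution algebra of the Frobenius kernel $\GG_{a(R)}$. Let $\exp$ be the truncated exponential. For commuting $p$-nilpotent matrices $B=(B_0,\dots,B_{R-1})$ put
\[
\varphi_B(t)=\prod_{s<R}\exp\bigl(t^{p^{R-1-s}}B_s\bigr).
\]
By \cite[\S1]{SFB1}, every homomorphism $\GG_{a(R)}\to G_K$ equals $\varphi_B$ for a unique $B$, and every homomorphism $\GG_a\to G_K$ has this form for some $R$. The $B_s$ generate the same matrix algebra as the coefficients of $\varphi_B$. So a matrix is centralised by $\varphi_B$ iff it commutes with all $B_s$.

\subsection{Periodic complexes}

Let $(L,\partial)$ be a $\ZZ/2$-graded complex with an endomorphism $\theta$ such that $\theta^p=0$. We define $\Per_\theta(L)$ to be $L\oplus L[1]$ with differential
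\[
\begin{pmatrix}\partial&\theta^{p-1}\\ \theta&-\partial\end{pmatrix}.
\]
This is the tensor product of $L$ with the matrix factorisation $(\theta,\theta^{p-1})$. Let $D=K[w_1,\dots,w_m]/(w_1^p,\dots,w_m^p)$.

\begin{Lemma}\label{Le:Per}
Let $L$ be any $\ZZ/2$-graded complex of $D$-modules, and let $\theta\in\rad D$ have linear part $\sum b_iw_i$. Assume that $b\ne0$ or $\theta=0$. Then $\Per_\theta(L)$ is acyclic iff $L\otimes\bigotimes_i(w_i,b_i^pw_i^{p-1})$ is acyclic.
\end{Lemma}

\begin{proof}
A complex is acyclic iff the cone of a given nilpotent endomorphism of it is acyclic. This settles the case $\theta=0$. Otherwise lift $\theta$ to $K[[w]]$. For coordinates $v_i$ and an expression $\theta^p=\sum v_ig_i$, the factorisation $\bigotimes(v_i,g_i)$ is the stabilisation of the residue field \cite[\S2]{Dy}, so its homotopy type does not depend on the choices. Taking $v_1=\theta$ and $g_i=0$ for $i>1$, and tensoring with $L$, gives an iterated cone of nilpotent endomorphisms of $\Per_\theta(L)$. On the other hand $\theta^p-\sum b_i^pw_i^p\in I^2$ for $I=(w_1^p,\dots,w_m^p)$. So we may also take $v_i=w_i$ and $g_i\equiv b_i^pw_i^{p-1}$ modulo $I$.
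\end{proof}

Let $\Gamma=\Lambda(\eps)\otimes D$ with $\eps$ in degree $-1$, and let $D^b(\Gamma)$ be the derived category of dg $\Gamma$-modules with finite dimensional cohomology. We represent its objects by bounded complexes. A \emph{test pair} is a pair $(a,\theta)$ with $a\in K$ and $\theta$ as in Lemma \ref{Le:Per}. We call $L$ \emph{singular} at $(a,\theta)$ if $\Per_\theta(L,d+a\eps)$ is not acyclic. This construction is exact and sends bounded acyclic complexes to acyclic ones, so the condition is defined on $D^b(\Gamma)$. By Lemma \ref{Le:Per} it only involves $a$ and the linear part of $\theta$.

\begin{Prop}\label{Pr:local}
Let $L,N\in D^b(\Gamma)$.
\begin{enumerate}
\item We have $L\in\thick(N)$ iff $N$ is singular at every test pair where $L$ is.
\item Let $D$ be the distribution algebra of a product of groups $\GG_{a(R)}$, and let $\eps$ be primitive. Then $L\otimes N$ is singular at a test pair iff both factors are.
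\end{enumerate}
\end{Prop}

\begin{proof}
The algebra $\Gamma$ is quasi-isomorphic to the Koszul complex on $0,w_1^p,\dots,w_m^p$ over $K[w]$. Let $V(L)\subseteq\mathbb A^{m+1}$ be the support of $\Ext_\Gamma(K,L)$ over the ring $K[\chi_0,\dots,\chi_m]$ of cohomology operators. By \cite{LP1,LP2}, extending \cite{CI}, the rule $\thick(L)\mapsto V(L)$ is an order isomorphism onto the closed cones. The module $\Ext_\Gamma(K,L)$ is the cohomology of the perfect dg $K[\chi]$-module
\[
(L[\chi],d+\chi_0\eps)\otimes\bigotimes_i(w_i,\chi_iw_i^{p-1}),
\]
for a suitable choice of the signs of the $\chi_i$; see \cite{AB}. By Lemma \ref{Le:Per}, $L$ is therefore singular at $(a,\theta)$ iff $(a,b_1^p,\dots,b_m^p)\in V(L)$. This gives (1). In (2) the unit generates, so thick subcategories are ideals, and $\thick(L\otimes N)=\thick(L)\cap\thick(N)$ by rigidity.
\end{proof}

\section{Support in the commutative model}\label{Se:Support}

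Let $H$ be an affine group scheme of finite type over $K$ with a finite dimensional representation $W$. Let $\AAA(H,W)$ be the derived category of finite dimensional $H$-equivariant dg modules over $\Lambda(W)$. Here $X\in W$ gives a generator $\eps_X$ of degree $-1$. Declaring these generators primitive makes $\AAA(H,W)$ a rigid tensor triangulated category under $\otimes_K$. By truncation it is generated by $\rep H$. We have $\AAA=\AAA(G,\Fg)$.

For $v=(X,B)\in\VVV_\fin(K)$ we use Friedlander's operator
\[
\theta_B=\sum_s\exp(tB_s)_*(u_s)\in\Dist(G_K).
\]
It satisfies $\theta_B^p=0$ and commutes with $\eps_X$.

\begin{Defn}
An object $M\in\AAA$ is singular at $v$ if $\Per_{\theta_B}(M_K,d+\eps_X)$ is not acyclic. The set of such $v\in\VVV_\fin(k)$ is denoted by $\supp M$.
\end{Defn}

\begin{Lemma}\label{Le:supp}
Let $M,N\in\AAA$.
\begin{enumerate}
\item If $B_s=0$ for $s\ge R$, then in the definition we may replace $\theta_B$ by the image of $u_{R-1}$ under $\varphi_B\colon\GG_{a(R)}\to G_K$.
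\item We have $\supp(M\otimes N)=\supp M\cap\supp N$. If $M\in\gen N$, then $\supp M\subseteq\supp N$.
\item The set $\supp M$ is admissible, and its equations also define the singular points over every $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Restrict along $(\GG_{a(R)})^R\to G_K$, $(a_s)\mapsto\prod\exp(a_sB_s)$. Then $\theta_B$ is the image of the sum over $s$ of the generator $u_s$ of the $s$-th factor. This sum is the linear part of the image of $u_{R-1}$ under $t\mapsto(t^{p^{R-1-s}})_s$. Thus (1) follows from Lemma \ref{Le:Per}; compare \cite{So}. Proposition \ref{Pr:local} and exactness give (2).

The degree in $t$ of the action of $\exp(tB_s)$ on $M$ is bounded independently of $B_s$. So $\theta_B$ acts on $M$ by a polynomial in $B_0,\dots,B_{r-1}$ with coefficients over $k$, for a fixed $r$. Singularity is then a closed $G$-stable rank condition on $\VVV_r$. The scaling \eqref{Eq:scale} replaces $(\eps_X,\theta_B)$ by $(c^p\eps_X,c\theta_B)$. Choose $\mu$ with $\mu^2=c^p$. Conjugate the new differential by the operator which is $\mu^j$ on the first copy of $M^j$ and $\mu^{j+1}/c$ on the second. The result is $\mu$ times the old differential.
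\end{proof}

\section{Detection}\label{Se:Detection}

The goal of this section is Lemma \ref{Le:C}.

\subsection{Rings}

A \emph{ring over $(H,W)$} will be a ring object $A$ in the homotopy category of $\Ind\AAA(H,W)$. It is zero iff its unit is zero. We put $\pi_*A=\Hom^*(\One,A)$. This commutes with extension of $K$, so non-zero rings stay non-zero after such an extension.

The functor $R\Hom_{\Lambda(W)}(K,-)$ to $\Ind D^b(\rep H)$ is right adjoint to inflation. It is conservative, because $\rep H$ generates. It is computed by the Koszul resolution, so it commutes with restriction to subgroups and sends $\One$ to $\Sym(W^*[-2])$. In particular
\begin{equation}\label{Eq:Hom}
\Hom^*_{\AAA(H,W)}(U,\One)=\Ext^*_H(U,\Sym(W^*[-2]))\qquad\text{for }U\in\rep H.
\end{equation}
The projection formula now yields two tests.
\begin{itemize}
\item[(R1)] If $H'\subseteq H$ and $A\otimes R\ind_{H'}^HK\ne0$, then $A$ is non-zero over $(H',W)$.
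\item[(R2)] Let $0\ne\tau\in(W^*)^H$, viewed as a morphism $\One\to\One[2]$. If $A\otimes\cone(\tau)\ne0$, then $A$ is non-zero over $(H,\ker\tau)$.
\end{itemize}
For (R2), note that the right adjoint of this restriction sends $\One$ to a shift of $\cone(\tau)$.

The next lemma is a form of the generic point construction of \cite{BIKP}.

\begin{Lemma}\label{Le:generic}
Let $A$ be a non-zero ring over $(H,W)$, and let $L$ be a vector space with a linear map to $\Hom(\One,\One[2])$. There are an algebraically closed extension $K'/K$ and a $K$-algebra homomorphism $\phi\colon\Sym L\to K'$ with the following properties.
\begin{enumerate}
\item $\phi$ kills every homogeneous element which is zero in $\pi_*A$.
\item $A_{K'}\otimes\cone(y_1)\otimes\dots\otimes\cone(y_r)\ne0$ for all $y_1,\dots,y_r$ in the kernel of $\phi\colon L\otimes K'\to K'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Fp$ be a prime minimal over the kernel of $\Sym L\to\pi_*A$. It is homogeneous, and we may replace $A$ by its homogeneous localisation at $\Fp$. Then each element of $\Fp$ is nilpotent in $\pi_*A$. If $L\subseteq\Fp$, take $\phi(L)=0$. Otherwise choose $x\in L\setminus\Fp$, and let $\phi$ be the natural map to an algebraic closure $K'$ of the fraction field of $\Sym L/(\Fp,x-1)$.

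The $y_i$ lie in $L_0\otimes K'$ for some finite dimensional $L_0$ containing $x$. Choose $z_1,\dots,z_e\in L_0$ whose images form a transcendence basis of $K(\phi(L_0))$, and let $F\subseteq K'$ be the field generated over $K$ by these images. The elements $z_i/x$ make $\pi_*A$ an $F$-vector space. Hence the $z_i-\phi(z_i)x$ form a regular sequence on $\pi_*A\otimes_KK'$. The tensor product $A'$ of $A_{K'}$ with their cones satisfies $\pi_*A'=\pi_*A\otimes_FK'$.

The $F$-subalgebra $C\subseteq\pi_0A$ generated by $L_0/x$ is finite, and $C\otimes_FK'$ acts faithfully on $\pi_*A'$. So its local factor at $\phi$ cuts out a non-zero summand. In other words, if $\Fq\subset\Sym(L_0\otimes K')$ is the homogeneous prime given by $\phi$, then $(\pi_*A')_\Fq$ is a non-zero $\Fq$-power torsion module. By the long exact sequence, this property survives tensoring with the cone of an element of $\Fq$.
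\end{proof}

\subsection{Kernels of additive characters}

We identify $\Hom(H,\GG_a)$ with $H^1(H,K)$ and use the Steenrod operations $P^i$ and $\beta P^i$ of \cite{May}; see also \cite[\S1]{SFB2}. On $H^1$ the operation $P^0$ is the Frobenius $F$. Put $x(\lambda)=\beta P^0\lambda\in H^2$.

For $\lambda\colon H\to\GG_a$ let $O_r$ be the pullback of the $\GG_a$-module of polynomials in $t$ of degree less than $p^r$. The constants give a morphism $\One\to O_r$.

\begin{Lemma}\label{Le:kernel}
Let $\lambda\ne0$. A ring $A$ over $(H,W)$ is non-zero over $(\ker\lambda,W)$ in each of the following cases.
\begin{enumerate}
\item The morphism $\One\to A\otimes O_r$ is non-zero for all $r$.
\item $A\otimes\bigotimes_{s<r}\cone(x(F^s\lambda))\ne0$ for all $r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In case (1) we get $A\otimes K[\GG_a]\ne0$, since $\One$ is compact. Over the unipotent group $H/\ker\lambda$ the module $K[\GG_a]$ is injective. So it is a sum of copies of $K[H/\ker\lambda]=R\ind_{\ker\lambda}^HK$, and (R1) applies.

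We show that (2) implies (1). Differentiation gives an exact sequence
\[
0\to K\to O_1\to O_1\to K\to0.
\]
On $\GG_a$ its class has weight $p$ and is non-zero on $\GG_{a(1)}$, so on $H$ it is a unit multiple of $x(\lambda)$. Since $O_r$ is the tensor product of the Frobenius twists $O_1^{(s)}$ for $s<r$, condition (2) gives $A\otimes O_r\ne0$.

Let $f\colon J\to\One$ be the fiber of $\One\to O_r$, and let $E$ be the span of $1$ and $t^{p^r}$. The polynomials of degree less than $2p^r$ form the module $O_r\otimes E$. Multiplication therefore factors the morphism $O_r\to O_r\otimes E$ through $O_r\to O_r\otimes O_r$. Passing to fibers, $O_r\otimes f$ factors through the action of $F^r\lambda\in H^1$ on $O_r$. This class has square zero, so $O_r\otimes f\otimes f=0$. If $\One\to A\otimes O_r$ were zero, then $A\otimes f$ would be a split epimorphism, because $A$ is a ring. This would force $A\otimes O_r=0$.
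\end{proof}

\subsection{Shrinking the group}

We call $H$ \emph{elementary} if it embeds in some $\GG_a^m$. Such a group is a product of copies of $\GG_a$, $\ZZ/p$ and groups $\GG_{a(r)}$ \cite[IV, \S3]{DG}. By \cite{CPSK} and the K\"unneth formula, its cohomology is $\Lambda(H^1)\otimes\Sym(x(H^1))$, and $x$ is injective and $p$-semilinear. We have $P^0x(\lambda)=x(F\lambda)$ and $P^1x(\lambda)=x(\lambda)^p$. The remaining operations vanish on $x(\lambda)$, and only $P^0$ and $\beta P^0$ can be non-zero on $H^1$.

\begin{Lemma}\label{Le:shrink}
Let $H$ be unipotent and let $A$ be a non-zero ring over $(H,W)$. Assume that $H$ is not elementary or that $\dim W\ge2$. After an extension of $K$, the ring $A$ is non-zero over a pair $(H',W')\ne(H,W)$ with $H'\subseteq H$ and $W'\subseteq W$.
\end{Lemma}

\begin{proof}
Suppose that $H$ is not elementary. The intersection $H_0$ of the kernels of all homomorphisms $H\to\GG_a$ is then non-trivial, and $V=H/H_0$ is elementary. We have $H^1(V,K)=H^1(H,K)$, and $H^1(H_0,K)^V\ne0$ by unipotence. The five-term sequence gives a non-zero class $c\in H^2(V,K)$ which vanishes on $H$. Write
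\[
c=\sum_{a=1}^h\lambda_a\mu_a+x(\nu),
\]
where the $2h$ classes $\lambda_a,\mu_a\in H^1$ are linearly independent.

Apply Lemma \ref{Le:generic} to $L=x(H^1(V,K))$ and extend scalars to $K'$. The formula
\[
\psi_i(\lambda)=\phi(x(F^i\lambda))^{1/p^{i+1}}
\]
defines linear forms on $H^1(V,K')$. By Lemma \ref{Le:kernel}(2) it suffices to find a common zero $\lambda\ne0$ of all $\psi_i$. The kernel of $H^*(V,K)\to H^*(H,K)$ is stable under the Steenrod operations. If $h=0$, it contains all $x(F^i\nu)$, so $\lambda=\nu$ works. If $h>0$, apply
\[
(P^0)^i\circ\beta P^{p^{j-1}}\circ P^{p^{j-2}}\circ\dots\circ P^1\circ\beta P^0
\]
to $c$, for $i\ge0$ and $j\ge1$; for $j=1$ the middle string is empty. By the Cartan formula the kernel contains
\[
\sum_a\Bigl(x(F^i\lambda_a)^{p^j}x(F^{i+j}\mu_a)-x(F^i\mu_a)^{p^j}x(F^{i+j}\lambda_a)\Bigr).
\]
Applying $\phi$ and taking $p^{i+j+1}$-th roots we obtain
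\[
\sum_a\bigl(\psi_i(\lambda_a)\psi_{i+j}(\mu_a)-\psi_i(\mu_a)\psi_{i+j}(\lambda_a)\bigr)=0.
\]
So the restrictions of the $\psi_i$ to the span of the $\lambda_a,\mu_a$ generate an isotropic subspace of its symplectic dual. This subspace is proper, and a common zero exists.

Now suppose that $\dim W\ge2$. If $\dim(W^*)^H\ge2$, Lemma \ref{Le:generic} for $L=(W^*)^H$ gives a form $\tau$ to which (R2) applies. Otherwise $(W^*)^H=K\tau$, and by (R2) we may assume that $\tau$ is invertible on $A$. Choose $\tau'\in W^*\setminus K\tau$ which is invariant modulo $\tau$. Then $H$ acts by $\tau'\mapsto\tau'+\lambda\tau$ for a non-zero $\lambda\colon H\to\GG_a$. For $m=p^r-1$, the equivariant map
\[
O_r\to\Sym^mW^*,\qquad g\mapsto\tau^mg(\tau'/\tau)
\]
sends $1$ to $\tau^m$. By \eqref{Eq:Hom} the morphism $\tau^m\colon\One\to\One[2m]$ factors through $O_r$. So $A\to A\otimes O_r$ is a split monomorphism, and Lemma \ref{Le:kernel}(1) applies.
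\end{proof}

\begin{proof}[Proof of Lemma \ref{Le:C}]
Assume that $M\notin\gen N$. Let $A$ be the tensor product of $M\otimes M^\vee$ with the idempotent ring of the localisation away from $\gen N$. Its formation commutes with restriction and with extension of scalars \cite{BF}. It vanishes over a pair $(H,W)$ iff $M\in\gen N$ in $\AAA(H,W)$.

Let $U\subset G$ be a maximal unipotent subgroup. By Kempf's theorem $k$ is a summand of $R\ind_U^Gk$, so $A$ is non-zero over $(U,\Fg)$. Apply Lemma \ref{Le:shrink} repeatedly. The process stops, since otherwise we would get an infinite descending chain of closed subgroups or subspaces over the union of the fields. Thus $A$ is non-zero over some $(H,KX)$, where $H\subset G_K$ is elementary and centralises the matrix $X$, which may be zero.

The inclusion of $H$ factors through a homomorphism $\rho\colon V=\GG_a^m\to G_K$ of the form $(a_j)\mapsto\prod\exp(a_jY_j)$, where the $p$-nilpotent matrices $Y_j$ commute with each other and with $X$. For the connected factors of $H$ this was recalled in \S2.2, and for a factor $\ZZ/p$ one takes the truncated logarithm of a generator. Hence $M\notin\thick(N)$ in $\AAA(V,K)$, where the odd generator $\eps$ acts as $\eps_X$.

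Choose $R$ such that the generators $u_{j,i}$ of $\Dist(V)$ with $i\ge R$ kill $M$ and $N$. Both objects are then inflated from the quotient $\Gamma=\Lambda(\eps)\otimes\Dist((\GG_{a(R)})^m)$ of $\Lambda(\eps)\otimes\Dist(V)$. So $M\notin\thick(N)$ in $D^b(\Gamma)$. By Proposition \ref{Pr:local} there is a test pair $(a,\sum b_{j,i}u_{j,i})$ at which $M$ is singular and $N$ is not. If $b=0$, put $B=0$. Otherwise consider
\[
\psi\colon\GG_{a(R)}\to(\GG_{a(R)})^m,\qquad t\mapsto\Bigl(\sum_ib_{j,i}^{1/p^i}t^{p^{R-1-i}}\Bigr)_j.
\]
The linear part of $\psi_*(u_{R-1})$ is $\sum b_{j,i}u_{j,i}$. Write $\rho\psi=\varphi_B$. In both cases Lemma \ref{Le:supp}(1) shows that $M$ is singular at $(aX,B)\in\VVV_\fin(K)$ and $N$ is not. By Lemma \ref{Le:supp}(3) and the Nullstellensatz there is such a point over $k$.
\end{proof}

\section{Steinberg modules}\label{Se:Steinberg}

We regard representations of $G$ as objects of $\AAA$ on which all $\eps_X$ vanish. Such an object is singular at $(X,B)$ iff it is not free over $k[\theta_B]/(\theta_B^p)$, so $X$ plays no role. Let $\St_r$ be the simple module of highest weight $(p^r-1)(n-1,\dots,1,0)$.

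\begin{Prop}\label{Pr:St}
The support of $\St_r$ is given by $B_0=\dots=B_{r-1}=0$.
\end{Prop}

\begin{proof}
A Frobenius twist $L^{(1)}$ is singular at $(B_0,B_1,\dots)$ iff $L$ is singular at $(B_1^{(1)},B_2^{(1)},\dots)$, where the entries are raised to the $p$-th power. Since $\St_r=\bigotimes_{s<r}\St_1^{(s)}$, it suffices to treat $r=1$. We do this for all $n$ simultaneously.

Fix $R\ge2$ and put $J=k[y_1,\dots,y_{R-1}]/(y_s^p)$. A tuple $B'=(B_1,\dots,B_{R-1})$ of commuting $p$-nilpotent operators on a vector space $V$ is the same as a $J$-module structure. Let $\Theta(V)\subseteq\End_J(V)$ be the set of $p$-nilpotent $B_0$ such that the Steinberg module $\St(V)$ of $\GL(V)$ is singular at $(B_0,B')$. We must show that $\Theta(V)=\{0\}$.

\emph{The set $\Theta(V)$ is finite.} The module $\St(V)$ is projective over the first Frobenius kernel $G_1$. So its support, a closed cone for a positive grading, meets $B'=0$ only in the origin. By the graded Nakayama lemma its projection to the coordinates $B'$ is finite.

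\emph{The set $\Theta(V)$ is not empty.} This is clear for $B'=0$. Otherwise we use the support theory of the Frobenius kernel $G_R$ from \cite[\S7]{SFB2}, which agrees with ours by Lemma \ref{Le:supp}(1). Every closed cone is a support. So there is a non-projective $G_R/G_1$-module $L$ which, as a $G_R$-module, is singular exactly at the tuples whose last $R-1$ entries lie on the weighted line through $B'$. Since $\Hom_{G_1}(\St(V),\St(V)\otimes L)=L$, the $G_R$-module $\St(V)\otimes L$ is not projective. Hence it is singular at a non-zero tuple. The last $R-1$ entries of this tuple are not all zero, and after scaling they equal $B'$.

The connected group $\Aut_J(V)$ acts on the finite set $\Theta(V)$. Hence $\Theta(V)$ lies in the centre of $\End_J(V)$.

Next take $V=J$, so that $\Theta(J)\subseteq J$. Grade $J$ by $\deg y_s=p^{-s}$, and let $\gamma_c$ be the automorphism $y_s\mapsto c^{1/p^s}y_s$. Conjugating by $\gamma_c$ and then scaling by $c^{-1}$ shows that $\Theta(J)$ is stable under all $c^{-1}\gamma_c$. By finiteness its elements are homogeneous of degree $1$. But the top degree of $J$ is $1-p^{1-R}$. So $\Theta(J)=\{0\}$.

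Finally let $B_0\in\Theta(V)$. The restriction of $\St(V\oplus J)$ to $\GL(V)\times\GL(J)$ has a summand which is $\St(V)\boxtimes\St(J)$ up to a character. This summand is the top weight space for the centre of $\GL(V)$ \cite[II.2.11]{Ja}. Proposition \ref{Pr:local}(2) gives $B_0\oplus0\in\Theta(V\oplus J)$. This element commutes with all $J$-linear maps $J\to V$, so $B_0=0$.
\end{proof}

\section{Realisation}\label{Se:Realisation}

We now prove Lemma \ref{Le:D}. Let $Z\subseteq\VVV_r$ be a non-empty closed $G$-stable cone. By \eqref{Eq:scale} with $c=-1$ we have $Z=-Z$.

\subsection{The construction}

Let $O=k[Z]$, with universal point $(Y,C_0,\dots,C_{r-1})$. Let $\Lambda^\vee$ be the exterior algebra on $\Fg^*$ in degree $1$, on which $\Lambda$ acts by contractions. Put $S=\Lambda^\vee\otimes\End(\St_r)$. With the diagonal action of $G$, the algebra $O\otimes S$ is an equivariant $\Lambda$-module. It carries two further $O$-linear operators:
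\begin{itemize}
\item the contraction $\eps_Y$ on $O\otimes\Lambda^\vee$;
\item the action $\theta'$ of $u_{r-1}$, where $\GG_{a(r)}$ acts on $O\otimes\End(\St_r)$ through $\varphi_C$ and trivially on $\Lambda^\vee$.
\end{itemize}
They commute with $G$, and in the graded sense with $\Lambda$ and with each other. They raise the degree in $O$ by $p$ and by $1$, respectively.

Let $\mathcal K=\Per_{\theta'}(O\otimes S,\eps_Y)$. Place $O_e\otimes S^j$ in degree $2\lfloor e/p\rfloor+j$ in the first copy, and in degree $2\lfloor(e-1)/p\rfloor+1+j$ in the second. The differential then has degree $1$. So $\mathcal K$ is an equivariant dg $\Lambda$-module which is bounded below and finite dimensional in each degree.

As a $\ZZ/2$-graded complex, $\mathcal K$ is finite free over $O$. Its fiber at a point $(Y,C)\ne0$ is acyclic: either $\eps_Y$ is exact on $\Lambda^\vee$, or $\theta'$ acts freely by Proposition \ref{Pr:St}. Lifting a contracting homotopy shows that $\mathcal K$ is acyclic near such a point. Thus $\mathcal K$ has finite dimensional cohomology. Its truncations $\tau^{\le m}\mathcal K$ for large $m$ therefore define one object $\mathcal K_Z\in\AAA$.

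\subsection{Its support}

\begin{Prop}\label{Pr:real}
The support of $\mathcal K_Z$ is the inverse image of $Z$.
\end{Prop}

\begin{proof}
Let $v=(X,B)$ with $B_s=0$ for $s\ge R$, where $R\ge r$. Let $\bar v\in\VVV_r$ be its image. The group $E=\GG_{a(R)}\times\GG_{a(r)}$ acts on the algebra $O\otimes S$: the first factor through $\varphi_B$ and $G$, and the second as above. The derivation $\delta=\eps_X+\eps_Y$ commutes with $E$. Let $u$ be the element $u_{R-1}$ of the first factor, and put $\eta=u+\theta'\in\Dist(E)$.

Since $\Per$ commutes with unions, $v\in\supp\mathcal K_Z$ iff $\Per_u\Per_{\theta'}(O\otimes S,\delta)$ is not acyclic. By Lemma \ref{Le:Per} this holds iff $T=\Per_\eta(O\otimes S,\delta)$ is not acyclic.

Now $T$ is a complex of finite modules over the subring $O^{p^R}$, on which $E$ acts trivially. For a closed point $z\in Z$ let $\underline f$ generate its ideal in this subring. By Nakayama's lemma, $T$ is acyclic at $z$ iff
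\[
A_z=\Kos(\underline f;O)\otimes S
\]
is not singular at $(1,\eta)$. Here $A_z$ is a ring object of $D^b(\Gamma)$ for $\Gamma=\Lambda(\delta)\otimes\Dist(E)$. We claim that $A_z$ is singular iff $z=-\bar v$. As $Z=-Z$, this proves the proposition.

The object $A_z$ is a finite extension of shifts of objects $F\otimes S$. Here $F$ is a Koszul homology module, so it is a $\GG_{a(R)}$-equivariant $O$-module of finite length supported at $z$.

Suppose that $z$ is not fixed by $\GG_{a(R)}$. After filtering $F$ by powers of the ideal of the orbit, we may assume that it is a module over $k[\GG_{a(R)}/\GG_{a(j)}]$ for some $j<R$. This ring contains $y=t^{p^{R-1}}$. On $F\otimes S$ the element $y$ commutes with $\delta$ and $\theta'$, and $[u,y]=\pm1$. So $\eta$ and $y$ generate a matrix algebra $M_p(k)$ which commutes with $\delta$. Hence $(F\otimes S,\delta)$ is the tensor product of $k[\eta]/(\eta^p)$ with a complex of vector spaces, and it is not singular. Note that $z\neq-\bar v$ in this case, since $-\bar v$ is fixed.

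Suppose that $z=(Y,C)$ is fixed, which means that $Y$ and the $C_i$ commute with all $B_s$. Then $F$ is filtered by copies of the residue field $k(z)$. So $A_z$ is built from $S_z=k(z)\otimes S$. Conversely, $S_z$ is an $A_z$-module and hence a retract of $A_z\otimes S_z$. By Proposition \ref{Pr:local}(2), $A_z$ is singular iff $S_z$ is, and this holds iff both factors $\Lambda^\vee$ and $\End(\St_r)$ are.

On $\Lambda^\vee$ we have $\delta=\eps_{X+Y}$. If $X+Y\ne0$ this operator is exact. Truncation then filters $\Lambda^\vee$ by equivariantly contractible complexes, so it is not singular. If $X+Y=0$, then $\Lambda^\vee$ has a trivial summand and is singular.

For $\End(\St_r)$ we restrict along $\GG_{a(R)}\to E$, $t\mapsto(t,t^{p^{R-r}})$. The image of $u_{R-1}$ has linear part $\eta$. Write $\varphi_{(B_0,\dots,B_{r-1})}\cdot\varphi_C=\varphi_{C'}$ on $\GG_{a(r)}$. Then $\GG_{a(R)}$ acts through the homomorphism attached to the tuple
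\[
(C'_0,\dots,C'_{r-1},B_r,\dots,B_{R-1}).
\]
By Proposition \ref{Pr:St}, this factor is singular iff $C'=0$, that is, iff $C_s=-B_s$ for $s<r$. The claim follows.
\end{proof}

The empty set is the support of $0$, so Lemma \ref{Le:D} is proved. Together with Lemmas \ref{Le:C}, \ref{Le:supp} and \ref{Le:Stone} it gives Theorem \ref{Th:B}.

\section{The reflection equation algebra}\label{Se:REA}

\subsection{The quantum group}

Let $\CCC=\rep G_q$ be the category of finite dimensional comodules over $k[G_q]$, with the braiding given by
\[
q\sum_ie_{ii}\otimes e_{ii}+\sum_{i\ne j}e_{ii}\otimes e_{jj}+(q-q^{-1})\sum_{i>j}e_{ij}\otimes e_{ji}.
\]
We use the following facts from \cite{PW,Ta}.

\begin{itemize}
\item[(F1)] The bialgebra $k[M_q]$ of quantum matrices has a PBW basis in its generators $x_{ij}$. So it is a Koszul algebra of global dimension $n^2$.
\item[(F2)] The $x_{ij}^\ell$ generate a central sub-bialgebra isomorphic to $k[M_n]$, and $k[M_q]$ is free over it. This gives the Frobenius embedding $\rep G\subset\CCC$, which multiplies weights by $\ell$.
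\item[(F3)] Let $\Fu$ be the Hopf algebra dual to $k[M_q]/(x_{ij}^\ell-\delta_{ij})$. It is generated by the entries of the two triangular matrices $L^\pm$ defined by the braiding. Their diagonal entries are $K_i^{\pm1}$, with $K_i^\ell=1$.
\item[(F4)] The quantum Steinberg module $\St_q\in\CCC$ is simple and projective over $\Fu$. The functor $U\mapsto U\otimes\St_q$ identifies $\rep G$ with a direct factor of $\CCC$. The functor $\Hom_\Fu(\St_q,-)$ vanishes on the complementary factor.
\item[(F5)] $H^j(G_q,k)=0$ for $j>0$.
\end{itemize}

\begin{Lemma}\label{Le:fact}
The braiding of an object of $\rep G$ with an object of $\CCC$, in either order, is the flip. The resulting quasitriangular structure on $\Fu$ is factorisable.
\end{Lemma}

\begin{proof}
Pairing with the standard comodule, in either order, sends $x_{ij}$ to a matrix of square zero for $i\ne j$, and $x_{ii}$ to a diagonal matrix with entries $1$ and $q$. So it sends $x_{ij}^\ell$ to $\delta_{ij}$. The first assertion follows by multiplicativity and duality, and the braiding descends to $\Fu$-modules.

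If a $\Fu$-module has trivial double braiding with the standard module, then $L^+=L^-$ on it. One of these matrices is upper and the other lower triangular. So their off-diagonal entries act by zero, and $K_i^2$ acts by $1$. As $\ell$ is odd, the module is trivial. Triviality of the M\"uger centre is equivalent to factorisability by \cite{Sh}.
\end{proof}

\subsection{Transmutation}

The braiding makes the passage from a bicomodule to its adjoint comodule an exact monoidal functor. It sends $k[M_q]$ to a graded algebra $Q$ in $\Ind\CCC$, the reflection equation algebra. This is the coend of the objects $M^\vee\otimes M$ over polynomial comodules $M$. We recall its standard structure \cite{Ma,BBJ,GJS}.

The algebra $Q$ has a half-braiding $\beta_M\colon Q\otimes M\to M\otimes Q$, the field goal transform, which makes it a commutative algebra in the Drinfeld centre. The counit $e\colon Q\to k$ is a homomorphism of algebras in $\Ind\CCC$. Every $M\in\CCC$ is a left $Q$-module by $a_M=(1\otimes e)\beta_M$. This is the action through the Drinfeld homomorphism $Q\to\Fu$, and on $\rep G$ it is given by $e$. From now on $k$ is a $Q$-module through $e$.

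By Lemma \ref{Le:fact}, transmutation does not affect multiplication by elements of $k[M_n]$, and on this subalgebra $\beta$ is the flip. The span of the $x_{ij}^\ell-\delta_{ij}$ is a $G$-module, which we identify with $\Fg$ by the trace form. So $Q$ is free over its central subalgebra $\Sym\Fg$. Factorisability says that the Drinfeld homomorphism identifies
\[
\bar Q=Q/\Fg Q
\]
with $\Fu$, compatibly with the adjoint action of $\Fu$.

Every right $Q$-module $E$ in $\Ind\CCC$ becomes a bimodule by means of $\beta_E$, functorially in $E$, and its two actions of $\Sym\Fg$ agree. For $E=k$ both actions are given by $e$. For $W\in\CCC$ and a left module $N$ with action $a$ we have
\begin{equation}\label{Eq:bimod}
(W\otimes Q)\otimes_QN=W\otimes N\quad\text{with action }(1\otimes a)(\beta_W\otimes1).
\end{equation}

\begin{Lemma}\label{Le:res}
The right $Q$-module $k$ has a finite resolution with terms $W_i\otimes Q$, where $W_i\in\CCC$ has the weights of the classical $G$-module $\Lambda^i\Fg$, not multiplied by $\ell$.
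\end{Lemma}

\begin{proof}
The Koszul complex of $k[M_q]$ consists of bicomodules. Its transmutation is a finite linear resolution $W_\bullet\otimes Q$ of $Q/Q_{>0}$, and the characters of the $W_i$ are determined by that of $Q$.

Filter $Q$ increasingly by degree, and place $k$ in filtration degree zero. Then $\operatorname{gr}k=Q/Q_{>0}$. Suppose that $N$ is a filtered module such that $\operatorname{gr}N$ is the $i$-th syzygy in the linear resolution. The lowest filtration step of $N$ is a subobject isomorphic to $W_i$. The resulting map $W_i\otimes Q\to N$ is strictly surjective, and the graded module of its kernel is the next syzygy. We conclude by induction.
\end{proof}

\subsection{The Steinberg embedding}

Let $\HHH$ be the category of left $\bar Q$-modules in $\CCC$. Define $j\colon\CCC\to\HHH$ by $jM=M\otimes\St_q$, with action $a_M\otimes1$. By \eqref{Eq:bimod} and the hexagon identity,
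\begin{equation}\label{Eq:jlinear}
(W\otimes Q)\otimes_QjM=j(W\otimes M).
\end{equation}

\begin{Lemma}\label{Le:j}
The functor $j$ has an exact right adjoint $\iota$ with $\iota j\cong\mathrm{id}$. If $\bar Q$ acts on $N$ through $e$, then $\iota N=\Hom_\Fu(\St_q,N)$.
\end{Lemma}

\begin{proof}
An object $N\in\HHH$ has an underlying action $h\cdot n$ of $\Fu$ and an action $h*n$ of $\bar Q\cong\Fu$. Let $s$ be the antipode. The formula $h\star n=s(h_{(1)})*(h_{(2)}\cdot n)$ defines a third action, which commutes with $*$. Its invariants $N^\star$ are the vectors on which $a_N$ and $*$ agree. As these are two morphisms $\bar Q\otimes N\to N$ in $\CCC$, the space $N^\star$ is a subobject of $N$. A morphism $M\to N$ in $\CCC$ is $\bar Q$-linear for $a_M$ iff it lands in $N^\star$. Therefore
\[
\iota N=(N\otimes\St_q^\vee)^\star
\]
is right adjoint to $j$. The action $\star$ on $N\otimes\St_q^\vee$ is the tensor product of $\star$ on $N$ with the usual action on $\St_q^\vee$. So $\iota N=\Hom_\Fu(\St_q,(N,\star))$, which is exact by (F4). On $jM$ the action $\star$ is the one on the factor $\St_q$, which gives $\iota jM=M$. If $\bar Q$ acts through $e$, then $\star$ is the underlying action.
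\end{proof}

In particular, $j\colon D^b(\CCC)\to D^b(\HHH)$ is fully faithful with right adjoint $\iota$.

\section{Descent to the commutative model}\label{Se:Descent}

This section contains the proof of Lemma \ref{Le:E}.

\subsection{The functors}

Let $\tilde Q=Q\otimes\Lambda$ be the Koszul complex on the central subspace $\Fg\subset Q$. It is a dg algebra in $\Ind\CCC$, and $\tilde Q\to\bar Q$ is a quasi-isomorphism. So $D^b(\HHH)$ is the derived category of dg $\tilde Q$-modules in $\Ind\CCC$ with finite dimensional cohomology. Let $\AAA_q$ be the analogous category for $\Lambda$.

The counit gives a homomorphism $\tilde Q\to\Lambda$. Restriction $i_*\colon\AAA_q\to D^b(\HHH)$ has the left adjoint
\[
i^*N=k\otimes_QN',
\]
where $N'\to N$ is a semi-free resolution built from modules $\tilde Q\otimes W$. By Lemma \ref{Le:res}, $i^*N$ has finite dimensional cohomology.

By (F4), the functor $F\mapsto F\otimes\St_q$ identifies $\AAA$ with a direct factor of $\AAA_q$. If $F'$ lies in the complementary factor, then $\iota i_*F'=0$ by Lemma \ref{Le:j}, and so $\Hom(i^*jM,F')=0$. Hence $i^*jM$ lies in the factor $\AAA$. In the other direction, the cohomology objects of $i_*(F\otimes\St_q)$ are the $j(H^mF)$, so this complex lies in the image of $j$. We can thus define $\Phi$ and $\Psi$ by
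\[
\Phi M\otimes\St_q=i^*jM,\qquad j\Psi F=i_*(F\otimes\St_q).
\]
Then $\Phi$ is left adjoint to $\Psi$. We have $\Psi\One=\One$, and $\Psi(U\otimes F)=U\otimes\Psi F$ for $U\in\rep G$.

\subsection{The two formulas}

\begin{proof}[Proof of Lemma \ref{Le:E}]
Let $E$ be a $Q$-bimodule on which the two actions of $\Sym\Fg$ agree, and let $N$ be a dg $\tilde Q$-module. Then $E\otimes_QN$ is a dg $\tilde Q$-module, where $Q$ acts on $E$ and the odd generators act on $N$. We apply this to the resolution $E_\bullet=W_\bullet\otimes Q$ of Lemma \ref{Le:res}, which is a resolution of bimodules. For a semi-free resolution $N'\to jM$ we obtain quasi-isomorphisms of dg $\tilde Q$-modules
\[
j\Psi\Phi M=k\otimes_QN'\longleftarrow E_\bullet\otimes_QN'\longrightarrow E_\bullet\otimes_QjM.
\]
By \eqref{Eq:jlinear} the last complex is a finite extension of shifts of the $j(W_i\otimes M)$. As $j$ is fully faithful, $\Psi\Phi M\in\gen M$.

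Next, \eqref{Eq:jlinear} and \eqref{Eq:bimod} give
\[
j(M\otimes\Psi F)\cong(M\otimes Q)\otimes_Qi_*(F\otimes\St_q)=M\otimes F\otimes\St_q.
\]
On the right, $Q$ acts by $a_M$ and the odd generators act on $F$. Choose a semi-free resolution $M'$ of the $\tilde Q$-module $(M,a_M)$. Make $M'\otimes F\otimes\St_q$ a $\tilde Q$-module by letting $Q$ act on $M'$ and the odd generators act primitively on $M'\otimes F$. It maps quasi-isomorphically to the module above, and it is semi-free over $Q$. Hence
\[
i^*j(M\otimes\Psi F)\cong(k\otimes_QM')\otimes F\otimes\St_q,
\]
with the diagonal action of $\Lambda$. We have $(k\otimes_QM')\otimes\St_q=\Phi M\otimes\St_q$, and $F$ braids with everything by the flip. So $\Phi(M\otimes\Psi F)\cong\Phi M\otimes F$.
\end{proof}

\section{Main result}

For $M\in\Perf(BG_q)$ we define
\[
\sigma(M)=\supp\Phi(M^\vee\otimes M),\qquad\Sigma=\sigma(\One)=\supp\Phi\One.
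\]
The following is a precise form of Theorem \ref{Th:A}.

\begin{Thm}
The map $\sigma$ induces a homeomorphism $\Spc(\Perf(BG_q))\cong|\Sigma|$. The matrix $X$ is nilpotent at every point of $\Sigma$. If $\ell\ge n$, then $\Sigma$ consists of all sequences in which $X$ is nilpotent.
\end{Thm}

\begin{proof}
Write $F_M=\Phi(M^\vee\otimes M)$. The evaluation $M^\vee\otimes M\to\One=\Psi\One$ factors through $\Psi F_M$ by adjunction. So $M$ is a retract of $M\otimes\Psi F_M$. With the first formula of Lemma \ref{Le:E} this gives
\begin{equation}\label{Eq:gen}
\gen M=\gen{\Psi F_M}.
\end{equation}
For $F\in\AAA$, the second formula and Lemma \ref{Le:supp}(2) show that
\begin{equation}\label{Eq:bound}
L\in\gen{\Psi F}\quad\Longrightarrow\quad\supp\Phi L\subseteq\supp F.
\end{equation}

If $L\in\gen M$, these two statements give $\sigma(L)\subseteq\sigma(M)$. In particular $\sigma(L)\subseteq\Sigma$ for all $L$. They also give $\supp\Phi M\subseteq\sigma(M)$. Conversely, let $\sigma(L)\subseteq\sigma(M)$. By Lemma \ref{Le:C}, $F_L$ lies in the thick subcategory generated by the $U\otimes F_M$ with $U\in\rep G$. Applying $\Psi$ and using \eqref{Eq:gen} we find $L\in\gen M$.

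For $F\in\AAA$ we now have
\[
\Sigma\cap\supp F=\supp\Phi\Psi F\subseteq\sigma(\Psi F)\subseteq\Sigma\cap\supp F,
\]
where the last inclusion uses \eqref{Eq:bound}. By Lemma \ref{Le:D}, every admissible subset of $\Sigma$ is thus a value of $\sigma$. Lemma \ref{Le:Stone} gives the homeomorphism.

It remains to determine $\Sigma$. The $G$-module $\Sym\Fg^*$ has a good filtration \cite[II.4.22]{Ja}. So \eqref{Eq:Hom} gives
\[
\Hom^*_\AAA(\One,\One)=k[c_1,\dots,c_n],
\]
where $c_i$ is the $i$-th coefficient of the characteristic polynomial, in degree $2i$. Let $C$ be the tensor product of the fibers of the morphisms $c_i\colon\One\to\One[2i]$. At a point $(X,B)$ the morphism $c_i$ acts on the periodic complex of $\One$ by the scalar $\pm c_i(X)$. So $\supp C$ is the set where $X$ is nilpotent.

The cone of the projection $C\to\One$ is built from objects $\One[m]$ with $m>0$. By (F5),
\[
\Hom^*_\AAA(\Phi\One,\One)=H^*(G_q,k)=k.
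\]
Hence the counit $\Phi\One\to\One$ lifts to a morphism $g\colon\Phi\One\to C$. Its adjoint makes $\One$ a retract of $\Psi C$. So $\Sigma\subseteq\supp C$ by \eqref{Eq:bound}.

Finally let $\ell\ge n$. We have $\Phi\One\otimes\St_q=(k\otimes_Q^Lk)\otimes\St_q$. So $H^{-i}(\Phi\One)$, viewed in $\CCC$, has the same character as $\Tor_i^Q(k,k)$. The weights of the former lie in $\ell\ZZ^n$. By Lemma \ref{Le:res} the weights of the latter are sums of distinct roots, and the coordinates of such a sum have absolute value at most $n-1$. Thus all these weights are zero, and $\Phi\One\in\thick(\One)$.

It follows that the cone of $g$ lies in $\thick(\One)$. Since $\Hom^*(C,\One)=k$, the morphism $g$ induces an isomorphism on $\Hom^*(-,\One)$. So its cone is zero, and $\Sigma=\supp C$.
\end{proof}

\end{document}
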